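\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pf}[1]{\langle\kern-.2em\langle #1\rangle\kern-.2em\rangle}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\A{\mathbb A}
\def\cO{\mathcal O}
\def\cH{\mathcal H}
\def\km{\mathfrak m}
\def\kb{\mathfrak b}
\def\kp{\mathfrak p}
\def\kt{\mathfrak t}
\def\so{\mathfrak{so}}

\begin{document}

\title[Exact Pythagoras numbers of function fields of curves]{The exact Pythagoras number of function fields of curves over number fields}
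\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Pythagoras number of the function field $F$ of any curve over a number field, which Benoist had shown to be at most $5$. If $F$ is real, it equals $5$ when $F$ embeds in an odd degree extension of $\Q_2$, and $4$ otherwise. We also extend Benoist's representation theorem, which concerns forms with constant coefficients, to an isotropy criterion for all quadratic forms of rank $\geq 5$ over $F$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Pythagoras numbers of function fields}

The \textit{Pythagoras number} $p(F)$ of a field $F$ is the number of squares needed to write every sum of squares of $F$. For a number field $k$, it is computed by the Hasse--Minkowski theorem. If $k$ is real, one finds $4$ when $k$ has a $2$-adic place of odd degree, and $3$ otherwise. The number $p(k(t))$ is also known, by work of Pourchet \cite{Pourchet} and of Hsia and Johnson \cite{HJ}. It equals $p(k)+1$ if $k$ is real.

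From now on, $C$ is a geometrically connected smooth projective curve over a number field $k$, and $F:=k(C)$. Using a Hasse principle of Kato \cite{Kato}, Colliot-Th\'el\`ene \cite{CT} proved that $p(F)\leq 7$. Pop \cite{Pop} lowered this bound to $6$, and Benoist \cite[Theorem 1.1]{Benoist} to $5$. As $p(\Q(t))=5$, no better bound holds for all curves. Our first result replaces Benoist's inequality with an equality.

\begin{thm}\label{main1}
Let $F$ be the function field of a curve over a number field. Then
$$p(F)=\begin{cases}
2&\text{if $-1$ is a square in $F$,}\\
3&\text{if $-1$ is a sum of $2$ squares in $F$, but not a square,}\\
5&\text{if $F$ embeds in a finite extension of $\Q_2$ of odd degree,}\\
4&\text{in all other cases.}
\end{cases}$$
\end{thm}

For instance, the conics over $\Q$ with equations $x^2+y^2=-1$, $x^2+y^2=3$ and $x^2+y^2=-3$ give the values $3$, $4$ and $5$.

The upper bound $5$ is Benoist's theorem, which we use. The upper bound $4$ in the last case follows directly from Kato's principle, applied as in \cite{CT,Pop}. The new point is that \textit{if $F$ is real, some sum of squares in $F$ is not a sum of $3$ squares}. Lower bounds for function fields are usually read off from a valuation (see \cite{Grimm}). This is not possible here. In the last case of Theorem \ref{main1}, all the completions of $F$ at closed points of $C$ have Pythagoras number at most $3$, and so do all the fields $k_v(C)$, where $v$ is a place of $k$.

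\subsection{Quadratic forms with nonconstant coefficients}

Benoist's bound rests on a criterion for a form $q_0$ of rank $\geq5$ \textit{with coefficients in $k$} to represent a function $f\in F^*$ \cite[Theorem 1.2]{Benoist}. It asks for local solutions that are all compatible with one line bundle on $C$. Our second result allows arbitrary coefficients in $F$. The compatibility is now expressed by spinor norms.

For a place $v$ of $k$, set $C_v:=C\times_kk_v$ and $F_v:=k_v(C_v)$. Let $F_x$ be the completion of $F$ at a closed point $x\in C$, and $F_P$ that of $F_v$ at a closed point $P\in C_v$. A vector over one of these complete fields is \textit{primitive} if its coordinates are integral and one of them is a unit. Two isotropic vectors $e,e'$ of a form $q$ over a field $K$ are \textit{spinor equivalent}, written $e\sim e'$, if $e'=ge$ for some $g\in\SO(q)(K)$ of trivial spinor norm.

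Let $q$ be a form of rank $r$ over $F$. A \textit{coherent family} for $q$ consists of isotropic vectors $e_x\in F_x^r$ for all closed points $x\in C$, almost all primitive, and of isotropic vectors $e_v\in F_v^r$ for all places $v$, subject to the following condition at each closed point $P\in C_v$. If $P$ lies above a closed point $x\in C$, then $e_v\sim e_x$ over $F_P$. Otherwise, $e_v$ is spinor equivalent over $F_P$ to a primitive vector. This notion does not depend on the choice of a basis over $F$.

\begin{thm}\label{main2}
A quadratic form $q$ of rank $r\geq 5$ over $F$ is isotropic if and only if it admits a coherent family and satisfies one of the following conditions:
\begin{enumerate}[label=(\roman*)]
\item\label{ci} $q$ has a subform of rank $4$ whose determinant is a square;
\item\label{cii} some isotropic form over $F$ has the same rank, determinant, Clifford invariant and signatures as $q$.
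\end{enumerate}
In this case, $q$ satisfies both conditions.
\end{thm}

Every form of rank $\geq5$ over $k$ satisfies \ref{ci}, by \cite[Proposition 8]{Pourchet}. Condition \ref{ci} is thus automatic for the forms $q_0\perp\langle -f\rangle$ studied by Benoist, and also for $q_0\perp\psi$, where $\psi$ is any form over $F$.

\subsection{Comments on Theorem \ref{main2}}

In rank $\geq7$, coherence only matters at real points. Let $\cH$ be the set of those connected components $\Gamma$ of the spaces $C_v(\R)$, for $v$ real, on which $q$ has signature $(r-1,1)$ or $(1,r-1)$ at all but finitely many points. Counting modulo $2$ the points of a divisor on each $\Gamma$ gives a map $\Pic(C)\to(\Z/2)^{\cH}$.

\begin{cor}\label{HP}
Let $q$ be a form of rank $r\geq7$ over $F$ that satisfies \ref{ci} or \ref{cii}. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item\label{ca} the map $\Pic(C)\to(\Z/2)^{\cH}$ is onto (for instance, $F$ is nonreal, or $F=\Q(t)$);
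\item\label{cb} $q=\langle a_1,\dots,a_{r-1},-f\rangle$, where $f$ and the $a_i$ are sums of squares.
\end{enumerate}
If $q$ is isotropic over all the fields $F_v$ and $F_x$, then it is isotropic over $F$.
\end{cor}

The bound $r\geq7$ is optimal, already over $\Q(t)$ (Proposition \ref{example}).

If $F$ is nonreal, condition \ref{cii} only involves the Brauer group of $F$. For $r=5$ or $7$, it then says that the even Clifford algebra of $q$ is not a division algebra. We do not settle whether \ref{ci} and \ref{cii} follow from the existence of a coherent family. In the cases just mentioned, this is a period--index problem.

\subsection{Outline of the proofs}

For Theorem \ref{main2}, we follow the plan of Pourchet and Benoist. Write $q=\varphi\perp-\psi$ with $\varphi$ as in \ref{ci}. One approximates local solutions of $\varphi(u)=\psi(y)$ by a global vector $y$, and one applies Kato's principle to $\varphi$ and $\psi(y)$.

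As $\varphi$ is not constant, it may be anisotropic over $F_v$ for infinitely many $v$, and weak approximation no longer suffices. We fix the jets of $y$ at the degenerate fibers of $q$, using the vectors $e_x$. At almost all places, it is then enough that $y$ be integral. At the remaining ones, coherence lets us move $e_v$ until it has the same jets. We conclude by strong approximation. Case \ref{cii} is then deduced from case \ref{ci}.

The lower bound in Theorem \ref{main1} comes from an obstruction of Brauer--Manin type. It is attached to a quaternion algebra $\alpha$ over $F$ and to a function $d$ that is a square at all the $p$-adic points where $\alpha$ does not split. Using Dirichlet's theorem, we construct such a pair with nonzero obstruction on every curve with real points.

\subsection{Structure of the article}

Section \ref{secKato} puts Kato's theorems in the form we need. Spinor equivalence is studied in Section \ref{secspin}, and the obstruction in Section \ref{secrec}. The main results are proved in Section \ref{secglobal}.

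\subsection{Notation and conventions}

Quadratic forms are nondegenerate and isotropic vectors are nonzero. We use the standard results of \cite{Lam} freely, and we set $\pf{a_1,\dots,a_n}:=\bigotimes_i\langle1,-a_i\rangle$. A function in $F$ is \textit{totally positive} if it is a nonzero sum of squares. By Artin's theorem, this holds for $f\in F^*$ exactly when $f$ takes no negative value on the spaces $C_v(\R)$. The field $F$ is real if and only if one of these spaces is nonempty.

The letter $x$ denotes a closed point of $C$, and $P$ a closed point of some $C_v$. We call $P$ \textit{real} if its residue field $\kappa(P)$ is $\R$, and \textit{$p$-adic} if $v$ is finite. The points $P$ above $x$ correspond to the places of the number field $\kappa(x)$, and $F_x\subset F_P$ has ramification index $1$. A point $P$ that lies above no $x$ is called \textit{transcendental}. All elements of $F^*$ are units at such a point.

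We write $\{a\}$ for the class of $a$ in $H^1(-,\Z/2)$, and we identify a quaternion algebra with its class in $H^2(-,\Z/2)$. We let $\partial_x$ and $\partial_P$ be the residue maps on $H^3(-,\Z/2)$. They take values in $\Br(\kappa(x))[2]$ and in $\Br(\kappa(P))[2]\subset\Z/2$.

\section{Kato's theorems and test fields}\label{secKato}

Let $v$ be a finite place of $k$. A \textit{test field} at $v$ is an extension $K$ of $F_v$ with a henselian valuation $|\cdot|$ that extends $v$. The valuation is written multiplicatively and may have any rank. By Hensel's lemma,
\begin{equation}\label{sq}
1+c\text{ is a nonzero square in $K$ whenever }|c|<|4|.
\end{equation}
If the residue field of $K$ is finite of odd characteristic, then diagonal forms of rank $\geq3$ with unit coefficients are isotropic over $K$.

For a $p$-adic point $P$, we compose the discrete valuation $\ord_P$ with the valuation of $\kappa(P)$. This makes $F_P$ a test field with finite residue field.

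The following statement is a variant of \cite[Propositions 2.2 and 2.3]{Benoist}.

\begin{prop}\label{Kato}
Let $\varphi$ be a form of rank $4$ over $F$ with square determinant, and let $f\in F^*$.
\begin{enumerate}[label=(\arabic*)]
\item If $\varphi$ represents $f$ over $F_v$ for all places $v$, it represents $f$ over $F$.
\item Let $v$ be finite. If $\varphi$ represents $f$ over all test fields at $v$, it represents $f$ over $F_v$. When $v\nmid2$, test fields with finite residue field suffice.
\item Let $v$ be archimedean. If $\varphi\perp\langle-f\rangle$ is indefinite at almost all real points of $C_v$, then $\varphi$ represents $f$ over $F_v$.
\end{enumerate}
\end{prop}

\begin{proof}
After scaling $\varphi$ and $f$, we have $\varphi=\pf{a,b}$. Over any extension of $F$, the form $\varphi$ represents $f$ if and only if $\pf{a,b,f}$ is hyperbolic, if and only if $\{a\}\cdot\{b\}\cdot\{f\}=0$ \cite[Theorem 12.1]{MS}. The map $H^3(F,\Z/2)\to\prod_vH^3(F_v,\Z/2)$ is injective by \cite[Theorem 0.8\,(2)]{Kato}, whence (1).

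By \cite[Proposition 5.2]{Kato}, a class in $H^3(F_v,\Z/2)$ is zero if it vanishes in the henselizations of $F_v$ at all codimension $1$ points of a proper regular model of $C_v$. At a point $P$ of the generic fiber, isotropy over the henselization is equivalent to isotropy over the test field $F_P$. At a generic point of the special fiber, the henselization $K$ is itself a test field. This proves the first part of (2).

Assume that $v\nmid2$. The residue field $\kappa$ of $K$ is a global field of odd characteristic. For a place $w$ of $\kappa$, let $K_w$ be the henselization of $K$ for the composite valuation. It is a test field with finite residue field. If $\pf{a,b,f}$ is hyperbolic over all the $K_w$, its two residue forms are hyperbolic over all completions of $\kappa$, hence over $\kappa$. It is then hyperbolic over $K$.

Finally, (3) follows from \cite[Satz 22]{Witt37} if $v$ is real, and from Tsen's theorem if $v$ is complex.
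\end{proof}

\section{Isotropic vectors on curves}\label{secspin}

We first show how to move an isotropic vector within its spinor class. We then construct coherent families in rank $\geq7$.

\subsection{Spinor equivalence}

Let $K$ be a field of characteristic $0$, and let $q\simeq\langle1,-1\rangle\perp\tilde q$ be an isotropic form of rank $r\geq5$ over $K$, with bilinear form $b$. Let $\Omega(K)\subset\SO(q)(K)$ be the kernel of the spinor norm. If $e$ is isotropic and $w\in e^\perp$, then
$$N_{e,w}:z\mapsto b(z,e)w-b(z,w)e$$
is a nilpotent element of $\so(q)$. Fix isotropic vectors $e,e^*$ with $b(e,e^*)=1$. The group $\Omega(K)$ is generated by the Eichler transformations $\exp(N_{e,w})$ and $\exp(N_{e^*,w})$, where $w\in\{e,e^*\}^\perp$ (see \cite[\S\S3--4]{Eichler} or \cite[\S6.4]{HO}). It is Zariski dense in $\SO(q)$.

\begin{lem}\label{classes}
Let $e$ and $e'$ be isotropic vectors of $q$.
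\begin{enumerate}[label=(\arabic*)]
\item One has $e'=ge$ for some $g\in\SO(q)(K)$. If $\lambda\in K^*$ represents the spinor norm of $g$, then $e'\sim\lambda e$. In particular, $\mu^2e\sim e$ for $\mu\in K^*$.
\item If $\tilde q$ is isotropic, then $e\sim e'$. The same holds if $r\geq7$ and $K=F_P$ for a point $P$ that is not real.
\end{enumerate}
\end{lem}

\begin{proof}
Witt's theorem provides $g$. The isometry that sends $(e,e^*)$ to $(\lambda e,\lambda^{-1}e^*)$ and fixes $\{e,e^*\}^\perp$ has spinor norm $\lambda$. This proves (1).

As $\SO(\tilde q)$ fixes $e$, we get $\lambda e\sim e$ for all $\lambda$ in the group generated by the products of two nonzero values of $\tilde q$. To prove (2), we check that this group is $K^*$. This is clear if $\tilde q$ is isotropic, which covers the case $\kappa(P)=\mathbb C$. Otherwise $P$ is $p$-adic and $\tilde q$ is anisotropic of rank $\geq5$. Its two residue forms are then nonzero, so the group contains an element of odd order at $P$. One of them has rank $\geq3$, so it represents all square classes of $\kappa(P)$ except at most one. The group therefore contains all units.
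\end{proof}

\subsection{Moving isotropic vectors}

The first half of the next proof is the classical argument for strong approximation in isotropic groups (see \cite{Harder}).

\begin{prop}\label{move}
Let $U$ be a connected smooth affine curve over a field $l$ of characteristic $0$, with function field $K$. Let $T\subset U$ be a finite closed subset, and let $q=\langle a_1,\dots,a_r\rangle$ with $r\geq5$ and $a_i\in\cO(U\setminus T)^*$. Let $e\in K^r$ be isotropic. Assume that, over the completion $K_P$, the vector $e$ is spinor equivalent to a given vector $e_P$ if $P\in T$, and to a primitive vector if $P\in U\setminus T$.

Then there is an isotropic vector in $K^r$ that is arbitrarily close to $e_P$ for $P\in T$, that is regular on $U\setminus T$, and whose first four coordinates have no common zero on $U\setminus T$.
\end{prop}

\begin{proof}
Let $T'$ be the union of $T$ and of the points of $U$ where $e$ is not primitive. For $P\in T'$, choose $g_P\in\Omega(K_P)$ that sends $e$ to $e_P$ if $P\in T$, and to a primitive vector otherwise. Complete $e$ to a pair $(e,e^*)$ over $K$. Inserting trivial factors if needed, write
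$$g_P=\prod_j\exp(N_{e_j,w_{j,P}}),$$
where the sequence $e_j\in\{e,e^*\}$ does not depend on $P$. As $U$ is affine, the Chinese remainder theorem gives vectors $w_j\in\{e,e^*\}^\perp$ over $K$, close to the $w_{j,P}$, such that the matrices $N_{e_j,w_j}$ are regular on $U\setminus T'$. Replace $e$ with its image under $\prod_j\exp(N_{e_j,w_j})$. Now $e$ is close to $e_P$ for $P\in T$, and primitive at all points of $U':=U\setminus T$.

Fix $P\in U'$. Over the local ring $\cO_{U,P}$, the vector $e$ belongs to a hyperbolic pair $(e,e^*)$. Consider the matrices $N_{e,w}$ and $N_{e^*,w}$ with $w\in\{e,e^*\}^\perp$ regular at $P$, and their conjugates under the group generated by their exponentials. They are nilpotent and regular at $P$. Their values at $P$ span a nonzero subspace of $\so(q(P))$ that is stable under $\Omega(\kappa(P))$. This subspace is an ideal, hence equals the simple Lie algebra $\so(q(P))$. After multiplying finitely many of these matrices by a function that is invertible at $P$, they become regular on $U$ and vanish to a high order along $T$.

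Since $U'$ is noetherian, we obtain nilpotent $N_1,\dots,N_s\in\so(q)$ that are regular on $U$, vanish to a high order along $T$, and span $\so(q(P))$ at all $P\in U'$. For $t\in\A^s$, set $\gamma(t):=\prod_i\exp(t_iN_i)$.

At a closed point $P\in U'$, the morphism $\gamma:\A^s_{\kappa(P)}\to\SO(q(P))$ is smooth at $0$, hence outside a proper closed subset $Z_P$. So the morphism $(t,t')\mapsto\gamma(t)\gamma(t')e(P)$ to the variety of isotropic vectors is smooth outside $Z_P\times Z_P$. The isotropic vectors whose first four coordinates vanish form a subset of codimension $\geq2$. Its inverse image therefore has codimension $\geq2$ in $\A^{2s}_{\kappa(P)}$. These inverse images are the fibers of a closed subset of $\A^{2s}\times U'$, which has dimension $\leq 2s-1$ and so does not dominate $\A^{2s}$. For general $(t,t')\in l^{2s}$, the vector $\gamma(t)\gamma(t')e$ is as required.
\end{proof}

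\subsection{Coherent families in rank at least \texorpdfstring{$7$}{7}}

\begin{prop}\label{coherent}
Let $q$ be a form of rank $r\geq7$ over $F$ that is isotropic over all the $F_v$ and $F_x$. If hypothesis \ref{ca} or \ref{cb} of Corollary \ref{HP} holds, then $q$ admits a coherent family.
\end{prop}

\begin{proof}
We may assume that $q$ is diagonal. By Lemma \ref{classes}\,(2), only the real points $P$ impose conditions.

Assume \ref{ca}. Start with primitive isotropic vectors $e_x$ and arbitrary isotropic vectors $e_v$. For a real point $P\in C_v$, set $e_P:=e_x$ if $P$ lies above $x$, and let $e_P$ be a primitive multiple of $e_v$ if $P$ is transcendental. Choose $\lambda_P\in F_P^*$ with $e_v\sim\lambda_Pe_P$. For almost all $P$, the coefficients of $q$ are units and both vectors are primitive. They are then related by an integral element of $\SO(q)$, whose spinor norm is a unit. We may thus assume that almost all the $\lambda_P$ are units. For a real component $\Gamma$, set $n_\Gamma:=\sum_{P\in\Gamma}\ord_P(\lambda_P)$.

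By \ref{ca}, after multiplying finitely many $e_x$ by uniformizers, $n_\Gamma$ is even for $\Gamma\in\cH$. A component $\Gamma\notin\cH$ contains a point $P$ such that $q$ has Witt index $\geq2$ over $F_P$. By Lemma \ref{classes}\,(2), we may choose this $\lambda_P$ freely, and so make $n_\Gamma$ even. By a theorem of Witt \cite[III, p.\,4]{Witt34}, there is then $g_v\in F_v^*$ with $\ord_P(g_v)=\ord_P(\lambda_P)$ at all real points of $C_v$. Replace $e_v$ with $e_v/g_v$. As squares do not matter, we may now take all the $\lambda_P$ in $\{\pm1\}$. Finally, multiply each $e_x$ by a unit whose sign at each real point $P$ above $x$ is $\lambda_P$. The resulting family is coherent.

Assume \ref{cb}. The form $q':=\langle a_1,\dots,a_{r-1}\rangle$ represents $f$ over all the $F_x$ and $F_v$, so we can choose the $e_x$ and the $e_v$ with last coordinate $1$. For almost all $x$, the reduction of $q'$ represents $f(x)$, and we take $e_x$ integral by Hensel's lemma. Let $P$ be real. All values of $q'$ in $F_P\simeq\R((\varpi))$ are squares, so $\SO(q')(F_P)$ has trivial spinor norms. If $P$ lies above $x$, an element of this group sends $e_v$ to $e_x$. If $P$ is transcendental, then $f$ and the $a_i$ are positive units at $P$, which forces $e_v$ to be primitive.
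\end{proof}

\section{A reciprocity obstruction}\label{secrec}

This section provides the lower bounds used in Section \ref{secglobal}.

\subsection{Admissible pairs}

Let $\alpha$ be a quaternion algebra over $F$ and let $d\in F$ be totally positive. We call the pair $(\alpha,d)$ \textit{admissible} if:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} at each $p$-adic point $P$, either $\alpha$ splits over $F_P$ or $d$ is a square in $F_P$;
\item\label{A2} at each point $x$ where $\alpha$ ramifies, $d$ is a square in $F_x$.
\end{enumerate}
At the points $x$ of \ref{A2}, choose square roots $\tau_x\in F_x$ of $d$. For a real point $P$, set $\tau_P:=\tau_x$ if $P$ lies above such an $x$, and let $\tau_P\in F_P$ be any square root of $d$ otherwise. Define
$$\varepsilon:=\sum_{P\text{ real}}\partial_P(\alpha\cdot\{\tau_P\})\in\Z/2.$$
If $\alpha$ is unramified at $P$, the corresponding term is $\frac12\ord_P(d)\,\alpha(P)$. So the sum is finite, and depends only on $\alpha$, $d$ and the $\tau_x$.

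\begin{prop}\label{rec}
Let $(\alpha,d)$ be admissible. Assume that there is $g\in F$ such that $d-g^2$ is totally positive and $g^2-d$ is a reduced norm of $\alpha$ over $F_v$ for all finite places $v$. Then $\varepsilon=0$ for every choice of the $\tau_x$.
\end{prop}

\begin{proof}
For $v$ finite, choose $u\in\alpha\otimes_F F_v$ with $\Nrd(u)=g^2-d$. Such elements are Zariski dense in the quadric that they define, so we can ensure that $c_v:=2g+\Trd(u)$ is nonzero. Let $P\in C_v$ and suppose that $d$ has a square root $\tau\in F_P$. With $z:=g+\tau$, one computes
$$\Nrd(u+z)=z(g-\tau)+z\,\Trd(u)+z^2=zc_v.$$
It follows that
\begin{equation}\label{descent}
\alpha\cdot\{g+\tau\}=\alpha\cdot\{c_v\}\quad\text{in }H^3(F_P,\Z/2).
\end{equation}

We define a class $j_x\in\Br(\kappa(x))[2]$ for each closed point $x\in C$.
\begin{itemize}
\item If $d$ has a square root $\tau_x\in F_x$, set $j_x:=\partial_x(\alpha\cdot\{g+\tau_x\})$. When $\alpha$ ramifies at $x$, we use the root already chosen.
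\item If $F_x(\sqrt d)/F_x$ is an unramified quadratic extension, set $j_x:=n_x\,\alpha(x)$, where $n_x$ is the common valuation of $g\pm\sqrt d$. This makes sense by \ref{A2}.
\item If $\ord_x(d)$ is odd, set $j_x:=0$.
\end{itemize}
Almost all the $j_x$ vanish. For $P$ above $x$, let $j_P$ be the image of $j_x$ in $\Br(\kappa(P))$. If $d$ is a square in $F_P$, the definition gives
\begin{equation}\label{jP}
j_P=\partial_P(\alpha\cdot\{g+\tau\}),
\end{equation}
where $\tau=\tau_x$ in the first case, and $\tau$ is either square root of $d$ in the second.

Let $P\in C_v$ be $p$-adic and lie above $x$. We claim that $j_P=\partial_P(\alpha\cdot\{c_v\})$. If $d$ is a square in $F_P$, this follows from (\ref{descent}) and (\ref{jP}). If not, $\alpha$ splits over $F_P$ by \ref{A1}, and both sides vanish.

If $P\in C_v$ is $p$-adic and transcendental, then $\partial_P(\alpha\cdot\{c_v\})=0$. Indeed, either $\alpha$ splits over $F_P$, or (\ref{descent}) applies with $\alpha$ unramified and $g+\tau$ a unit.

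The reciprocity law on $C_v$ states that the corestrictions to $k_v$ of the residues of a symbol add up to zero \cite[\S7.4]{GS}. Corestriction preserves local invariants, so $\sum_{P\in C_v}\partial_P(\alpha\cdot\{c_v\})=0$. Hence the $j_P$, for $P$ a $p$-adic point, add up to zero. The local invariants of each $j_x$ also add up to zero. We conclude that $\sum_{P\text{ real}}j_P=0$.

Let $P$ be real. As $d-g^2$ is totally positive, $1+g/\tau$ is positive for both orderings of $F_P\simeq\R((\varpi))$, hence is a square. So (\ref{jP}) reads $j_P=\partial_P(\alpha\cdot\{\tau_P\})$. Transcendental points do not contribute to $\varepsilon$, and therefore $\varepsilon=0$.
\end{proof}

\subsection{Admissible pairs on real curves}

\begin{prop}\label{pair}
Assume that $F$ is real. Then there are a prime number $\ell$ and $h,d\in F^*$ such that the quaternion algebra $\alpha:=(-\ell,h)$ and $d$ form an admissible pair, with $\varepsilon\neq0$ for some choice of the $\tau_x$.
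\end{prop}

\begin{proof}
Choose a closed point $x_0\in C$ whose residue field $E_0$ is real. Apply Chebotarev's theorem to a complex conjugation fixing $E_0$ in a Galois number field that contains $E_0(\zeta_8)$. We get a prime $\ell\equiv7\bmod 8$ and a place $w_0$ of $E_0$ with completion $\Q_\ell$. Note that $-\ell$ is a square in $\Q_2$, and that $(-\ell,-1)$ does not split over $\Q_\ell$.

Fix a nonconstant $t\in F$. Let $R$ be the integral closure of $\Z[\ell/(t^2+\ell)]$ in $F$. It is a finitely generated ring, and $A:=R\otimes\Q$ is the ring of the complement $U\subset C$ of the zeros of $t^2+\ell$. All real points lie above $U$. By Bertini's theorem, there is a nonzero $h\in A$ that vanishes at $x_0$ and has only simple zeros on $U$. Multiplying $h$ by an integer, we may assume that $h\in R$.

The algebra $E:=A/hA$ is a product of number fields, one of which is $E_0$. Choose a positive multiple $M$ of $2\ell$ such that
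\begin{equation}\label{M}
(R/hR)[1/M]=\cO_E[1/M]\quad\text{and}\quad M\cO_E\subset\mathrm{Im}(R\to E).
\end{equation}

By Dirichlet's theorem for ray classes, there is $\tau_0\in\cO_{E_0}$ that generates a prime ideal $\kp\nmid M$ and has the following properties. It is negative at exactly one real place, it is very close to $-1$ at $w_0$, and it is very close to $1$ at the other places dividing $M$. Away from $\kp$, the algebra $(-\ell,\tau_0)$ ramifies at exactly two places, namely $w_0$ and one real place. By Hilbert reciprocity it splits at $\kp$, so $-\ell$ is a square modulo $\kp$.

Let $\tau\in\cO_E$ have component $\tau_0$ in $E_0$ and $1$ in the other factors. Then $\tau^2\in1+M^2\cO_E$. By (\ref{M}), it lifts to some $d_0\in1+MR$. The real points form a compact set, and $d_0$ is positive at the real zeros of $h$. So for a large integer $N$, the function
$$d:=d_0+NMh^2\in 1+MR$$
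is positive at all real points. In particular, it is totally positive.

We check \ref{A1}. Let $P$ be a $p$-adic point such that $\alpha$ does not split over the test field $F_P$. Then $-\ell$ is not a square in $F_P$. Hence $p$ is odd, and $|t^2+\ell|\geq|\ell|$ by (\ref{sq}). It follows that $R$ lies in the valuation ring of $F_P$. If $p\mid M$, then $d$ is a square by (\ref{sq}). Assume that $p\nmid M$. As $\alpha$ does not split, $h$ is not a unit, so $|h|<1$. By (\ref{M}), the map from $R$ to the finite residue field of $F_P$ factors through $\cO_E[1/M]$, and it sends $d$ to the square of the image of $\tau$. This image is nonzero, for otherwise the residue field would contain $\cO_{E_0}/\kp$ and $-\ell$ would be a square in $F_P$. So $d$ is a square in $F_P$.

At the points of $C\setminus U$, the constant $-\ell$ is a square in $F_x$. So $\alpha$ only ramifies at zeros of $h$ on $U$, where $d$ takes the nonzero value $\tau^2$. This proves \ref{A2}. Let $\tau_x$ be the square root of $d$ whose value at $x$ is that of $\tau$.

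At a real point $P$, the element $\tau_P$ is a unit and $\alpha=\{-1\}\cdot\{h\}$. Thus $\partial_P(\alpha\cdot\{\tau_P\})\neq0$ if and only if $h(P)=0$ and $\tau_P(P)<0$. This happens at exactly one point, so $\varepsilon\neq0$.
\end{proof}

\section{The global theorems}\label{secglobal}

\subsection{Forms containing a multiple of a norm form}

We begin with case \ref{ci} of Theorem \ref{main2}.

\begin{thm}\label{casei}
Let $q=\varphi\perp-\psi$ be a form of rank $r\geq5$ over $F$, where $\varphi$ has rank $4$ and square determinant. If $q$ admits a coherent family, then $q$ is isotropic.
\end{thm}

\begin{proof}
Write $q=\langle a_1,\dots,a_r\rangle$ with $\varphi=\langle a_1,\dots,a_4\rangle$, and write vectors as $(u,y)$, where $u$ has four coordinates. Let $(e_x,e_v)$ be a coherent family. Call a test field \textit{relevant} if $\varphi$ is anisotropic over it. Call a real point \textit{relevant} if $a_1,\dots,a_4$ are invertible there and have the same sign.

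\begin{Step}
Choice of an affine curve.
\end{Step}
Choose $g\in F$ such that $h:=4a_1/(a_1+a_2g^2)$ is defined and nonconstant. Let $R$ be the integral closure of $\Z[h]$ in $F$. Then $A:=R\otimes\Q$ is the ring of the complement $U\subset C$ of the poles of $h$. Set $A_v:=A\otimes_kk_v$.

If $|h|>1$ in a test field, then $-a_2g^2/a_1=1-4/h$ is a nonzero square by (\ref{sq}), and $\varphi$ is isotropic. Therefore
\begin{equation}\label{bounded}
|c|\leq1\text{ for all $c\in R$, in all relevant test fields.}
\end{equation}
Similarly, the relevant real points lie in the compact set $\{0\leq h\leq4\}$, so each element of $R$ is bounded on them.

\begin{Step}
Congruence conditions.
\end{Step}
Let $T\subset U$ be a nonempty finite closed subset, outside of which the $a_i$ are invertible and the $e_x$ are primitive. Let $\kt=\prod_{x\in T}\km_x\subset A$ be its ideal. As $\Omega(F_x)$ is Zariski dense, we may assume that the first coordinate $u_{x,1}$ of $e_x$ is nonzero for $x\in T$. Set $m_x:=\ord_x(a_1u_{x,1}^2)$, and let $\kb$ be the fractional ideal $\prod_{x\in T}\km_x^{m_x+1}$.

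Fix $n\geq1$, and choose $z_0=(u_0,y_0)\in F^r$ regular on $U\setminus T$ with $z_0\equiv e_x\bmod\km_x^n$ for $x\in T$. We take $n$ so large that the following holds over $A$ and over all the $A_v$. If $z=(u,y)$ is congruent to $z_0$ modulo $\kt^n$, then $a_1u_1^2$ has order $m_x$ at the points above $x\in T$, and $q(z)$ lies in the fractional ideal generated by $\kb$. This is possible because $q(e_x)=0$.

Let $\delta_1,\dots,\delta_m$ be nonzero generators of the $A$-module $(\kt^n)^{\oplus(r-4)}$. Define
$$y(X):=y_0+\sum_jX_j\delta_j\quad\text{and}\quad G(X):=\psi(y(X))-\varphi(u_0).$$
The polynomial $G$ takes values in $\kb$ on $k^m$, so its coefficients lie in $\kb$.

\begin{Step}
Almost all places.
\end{Step}
Let $c\in F$ vanish at all points of $T$. We claim that, for almost all $v$, one has $|c|<1$ in every relevant test field at $v$ with finite residue field.

Assume first that $c\in\kt$. For suitable integers $N$ and $M$, the ring $R[1/M]$ contains $c$ and the $c^Na_i^{\pm1}$. If $v\nmid2M$, then $|c|\leq1$ by (\ref{bounded}). Equality would force the $a_i$ to be units, and $\varphi$ would be isotropic. In general, write $c=c'/(1+c'')$ with $c',c''\in\kt$. The claim follows.

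Apply the claim to the coefficients of $G/(a_1u_{0,1}^2)$. Let $S$ be a finite set containing the exceptional places, the $2$-adic places and the archimedean places. Consider a relevant test field at $v\notin S$ with finite residue field, and $\xi\in A^m$ with $|\xi_j|\leq1$ for all $j$. Then
\begin{equation}\label{good}
\psi(y(\xi))=a_1u_{0,1}^2(1+c)+\sum_{i=2}^4a_iu_{0,i}^2\quad\text{with }|c|<1.
\end{equation}

\begin{Step}
The places in $S$.
\end{Step}
Fix $v\in S$. By coherence, Proposition \ref{move} applies to $e_v$ on $U\times_kk_v$, with the vectors $e_x$ prescribed above $T$. It gives an isotropic vector $(u_v,y_v)$, congruent to $z_0$ modulo $\kt^nA_v$, such that $u_v$ does not vanish at any point above $U\setminus T$. Write $y_v=y(\xi_v)$ with $\xi_v\in A_v^m$.

The fractional ideal of $A_v$ generated by the $a_iu_{v,i}^2$ contains $\kb A_v$, as one checks at each closed point. Since $\varphi(u_v)=\psi(y_v)$, one has
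$$\psi(y(\xi_v+X))-\varphi(u_v)=G(\xi_v+X)-G(\xi_v).$$
The right-hand side has coefficients in $\kb A_v$ and no constant term. We can therefore write
\begin{equation}\label{bad}
\psi(y(\xi_v+X))=\sum_{i=1}^4a_iu_{v,i}^2\,\big(1+G_{v,i}(X)\big),
\end{equation}
where the $G_{v,i}\in A_v[X]$ have no constant term.

\begin{Step}
Approximation.
\end{Step}
By Tsen's theorem, $\varphi$ is isotropic over $k'(C)$ for some finite extension $k'/k$. Let $v_0\notin S$ split completely in $k'$, so that $\varphi$ is isotropic over $F_{v_0}$.

Choose $c_1=1,c_2,\dots,c_s\in R$ such that $\xi_{v,j}=\sum_i\lambda_{v,i,j}c_i$ with $\lambda_{v,i,j}\in k_v$, for all $v\in S$ and all $j$. By strong approximation, there are $\lambda_{i,j}\in k$ that are close to the $\lambda_{v,i,j}$ for $v\in S$ and integral outside $S\cup\{v_0\}$. Set $\xi_j:=\sum_i\lambda_{i,j}c_i$ and $f:=\psi(y(\xi))$. As there are infinitely many choices for $\lambda_{1,1}$, we can ensure that $y(\xi)\neq0$. If $f=0$, we are done. Otherwise, we check with Proposition \ref{Kato} that $\varphi$ represents $f$ over every $F_v$. Only relevant test fields and relevant real points need to be considered.
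\begin{enumerate}[label=(\alph*)]
\item If $v=v_0$ or $v$ is complex, then $\varphi$ is isotropic over $F_v$.
\item If $v\notin S\cup\{v_0\}$, then $|\xi_j|\leq1$ by (\ref{bounded}). Apply (\ref{good}) and (\ref{sq}).
\item Let $v\in S$ be finite. If the approximation is good enough, (\ref{bounded}) gives $|G_{v,i}(\xi-\xi_v)|<|4|$ in all relevant test fields at once. Apply (\ref{bad}) and (\ref{sq}).
\item Let $v$ be real. If the approximation is good enough, $|G_{v,i}(\xi-\xi_v)|<1$ at all relevant real points. By (\ref{bad}), $f$ has the sign of $a_1$ at almost all of them.
\end{enumerate}
By Proposition \ref{Kato}\,(1), $\varphi$ represents $f$ over $F$. Hence $q$ is isotropic.
\end{proof}

\subsection{Proofs of Theorem \ref{main2} and Corollary \ref{HP}}

Let $I(F)$ be the fundamental ideal of the Witt ring of $F$. When $k$ is totally imaginary, the next lemma follows from a theorem of Suresh \cite{Suresh}.

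\begin{lem}\label{torsion}
Every torsion element of $I^3(F)$ is the class of a scalar multiple of a $3$-fold Pfister form.
\end{lem}

\begin{proof}
We first show that a torsion form of rank $\geq10$ that satisfies \ref{ci} is isotropic. For $v$ finite, all forms of rank $\geq9$ over $F_v$ are isotropic, by theorems of Parimala and Suresh \cite{PS} and of Leep \cite{Leep}. For $v$ archimedean, use \cite[Satz 22]{Witt37} or Tsen's theorem. Over $F_x$, one of the two residue forms has rank $\geq5$ and signature $0$ at all real places of $\kappa(x)$, so it is isotropic. As $\cH=\varnothing$, Proposition \ref{coherent} and Theorem \ref{casei} apply.

By a theorem of Arason and Elman \cite[\S2]{AE}, the torsion of $I^3(F)$ is generated by torsion $3$-fold Pfister forms. By induction, it suffices to treat $\lambda_1\rho_1\perp\lambda_2\rho_2$, where $\rho_1,\rho_2$ are such forms and $\lambda_i\in F^*$. We apply the previous paragraph three times.

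First, $\lambda_1\rho_1\perp\lambda_2\rho_2$ is isotropic. As Pfister forms are round, we may assume that $\lambda_2=-\lambda_1$. Second, the form $\rho_1'\perp-\rho_2'$ of rank $14$ is isotropic, where the prime denotes the pure subform. So $\rho_i\simeq\pf{a,b_i,c_i}$ with a common $a$, by \cite[X.1.5]{Lam}. Third, the form $\pf a\otimes(\pf{b_1,c_1}'\perp-\pf{b_2,c_2}')$ of rank $12$ is isotropic. By \cite[X.1.10]{Lam}, we may assume that $b_1=b_2$. Then $\rho_1\perp-\rho_2$ is Witt equivalent to $\pf{a,b_1}\otimes\langle-c_1,c_2\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume that $q$ has an isotropic vector $e$. Then $e_x=e_v=e$ is a coherent family, and \ref{cii} is clear. Moreover, $q$ contains some $\langle1,-1,a,b,c\rangle$, hence $\langle abc,a,b,c\rangle$. So \ref{ci} holds too.

For the converse, in view of Theorem \ref{casei}, it remains to show that \ref{cii} implies \ref{ci}. Let $q_1\perp\langle1,-1\rangle$ be a form as in \ref{cii}. The class of $q\perp-q_1$ lies in $I^3(F)$ by Merkurjev's theorem, and it is torsion because its signatures vanish. By Lemma \ref{torsion}, it is the class of a scalar multiple $\rho$ of a $3$-fold Pfister form.

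The form $q\perp-\rho$ of rank $r+8$ is Witt equivalent to $q_1$, so it has Witt index $\geq5$. Hence $q$ and $\rho$ have a common subform $\eta$ of rank $5$. Write $\rho\simeq\eta\perp\lambda\langle a,b,ab\rangle$ and set $\pi:=\langle1,a,b,ab\rangle$. By \cite[X.1.5 and X.1.10]{Lam}, one has $\rho\simeq\lambda\pi\perp\mu\pi$ for some $\mu\in F^*$. Witt cancellation gives $\eta\simeq\langle\lambda\rangle\perp\mu\pi$, which proves \ref{ci}.
\end{proof}

Corollary \ref{HP} follows from Theorem \ref{main2} and Proposition \ref{coherent}. The next example shows that it fails in rank $6$, even when \ref{ci}, \ref{ca} and \ref{cb} all hold.

\begin{prop}\label{example}
Let $F=\Q(t)$. The equation
$$y_1^2+3(y_2^2+y_3^2)+3(t^2+7)(y_4^2+y_5^2)=t^2+16$$
has solutions in all the $F_v$ and all the $F_x$, but none in $F$.
\end{prop}

\begin{proof}
Set $a:=t^2+7$, $d:=t^2+16$ and $\alpha:=(-1,-a)$. The norm form of $\alpha$ is $\pi:=\langle1,1,a,a\rangle$. As $a=t^2+2^2+3$ is a reduced norm of $(-1,-3)$, one has
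$$\alpha\cdot\{-3\}=\{-1\}\cdot\{-1\}\cdot\{-3\}=\{-1\}^3.$$
This class vanishes over the fields $\Q_p(t)$ and over the nonreal $F_x$, where $-1$ is a sum of $4$ squares. Over these fields, $\pi$ represents $-3$, so $\langle1\rangle\perp3\pi$ is isotropic and represents $d$. Over $\R(t)$, the equation is clearly solvable. Over a real $F_x$, the elements $a$ and $d$ are totally positive constants up to squares, and the Hasse--Minkowski theorem over $\kappa(x)$ gives a solution.

We claim that $(\alpha,d)$ is admissible. The algebra $\alpha$ only ramifies at $\{a=0\}$, where $d=9$, so \ref{A2} holds. To check \ref{A1}, we work in the test field $F_P$.

Let $p$ be odd. If $|t|>1$, then $d$ is a square. If $|a|=1$, then $\alpha$ splits. If $|a|<1$ and $p\neq3$, then $d=9+a$ is a square. If $|a|<1$ and $p=3$, then $-1$ is a square and $\alpha$ splits.

Let $p=2$. If $|t|>|2|$, then $d$ is a square by (\ref{sq}). Otherwise, $-a=1+4s$ with $|s|\leq1$. By Hensel's lemma, the equation $1+Y-sY^2=-1$ has a solution. It can be rewritten as $(1+Y/2)^2+a(Y/2)^2=-1$, so $\alpha$ splits.

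The only real point that contributes to $\varepsilon$ is $t=\infty$, and $\varepsilon\neq0$. Suppose that the equation has a solution in $F$. Then $d-y_1^2$ is nonzero, hence totally positive. Moreover, $y_1^2-d=-3\,\pi(y_2,\dots,y_5)$ is a reduced norm of $\alpha$ over all the $\Q_p(t)$. This contradicts Proposition \ref{rec}.
\end{proof}

\subsection{Computing the Pythagoras number}

We use the following fact twice. If $K$ is a finite extension of some $k_v$, with $v$ finite, and if $C(K)\neq\varnothing$, then $C$ has a closed point $x$ with $\kappa(x)\subset K$. To see this, apply the inverse function theorem to an element of $F$ that is \'etale at some $K$-point, and use the density in $K$ of the elements that are algebraic over $k$.

\begin{lem}\label{dyadic}
If $F$ embeds in an extension of $\Q_2$ of odd degree, then $p(F)\geq5$. If not, then $(-1,-1)$ splits over $F_v$ for all finite places $v$, and $p(F)\leq4$.
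\end{lem}

\begin{proof}
Assume that $F\subset K$ with $[K:\Q_2]$ odd. Then $C(K)\neq\varnothing$. Choose $x$ with $\kappa(x)\subset K$, and a uniformizer $t\in F$ at $x$. As $-7$ is a square in $\Q_2$, for large $N$ the function $t$ takes the value $2^N\sqrt{-7}$ at a $K$-point where it is \'etale. The sum of squares $t^2+7\cdot4^N$ has a simple zero there. The form $\langle1,1,1,1\rangle$ is anisotropic over $K$, by Springer's theorem, so nonzero sums of $4$ squares have even order at $K$-points. Hence $p(F)\geq5$.

Suppose next that $(-1,-1)$ does not split over $F_v$, for some finite $v$. Then $k_v$ is an extension of $\Q_2$ of odd degree. By a theorem of Roquette \cite{Roquette}, the order of the kernel of $\Br(k_v)\to\Br(F_v)$ is the greatest common divisor of the degrees of the closed points of $C_v$. So $C$ has a point over an odd degree extension $K$ of $k_v$. The set $C(K)$ is then uncountable. One of its elements therefore maps to the generic point of $C$, and $F$ embeds in $K$.

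Thus, if there is no such embedding, $\langle1,1,1,1\rangle$ is isotropic over $F_v$ for all finite $v$. By Proposition \ref{Kato}\,(1) and (3), it represents all totally positive elements of $F$.
\end{proof}

\begin{thm}\label{lower}
If $F$ is real, then $p(F)\geq4$.
\end{thm}

\begin{proof}
By Lemma \ref{dyadic}, we may assume that $(-1,-1)$ splits over $F_v$ for all finite $v$. Let $\ell$, $h$ and $d$ be as in Proposition \ref{pair}. We show that $\ell$ and $\ell d$ are not both sums of $3$ squares in $F$.

Assume that they are. Then there are pure quaternions $y_0$ and $y$ in the algebra $(-1,-1)$ over $F$, with $\Nrd(y_0)=\ell$ and $\Nrd(y)=\ell d$. After conjugating $y$, we may assume that it is not proportional to $y_0$. Write $y=gy_0+y_1$, where $g\in F$ and $y_1\neq0$ is orthogonal to $y_0$. Then $d-g^2=\Nrd(y_1)/\ell$ is totally positive.

The elements $y_0$ and $y_0y_1$ anticommute, and their squares are $-\ell$ and $\ell^2(g^2-d)$. Hence $(-\ell,g^2-d)\simeq(-1,-1)$. For $v$ finite, this algebra splits over $F_v$, so $\langle1,\ell\rangle$ represents $g^2-d$ over $F_v$. In particular, $g^2-d$ is a reduced norm of $(-\ell,h)$ over $F_v$. Proposition \ref{rec} now contradicts Proposition \ref{pair}.
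\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The identity $f=(\frac{f+1}2)^2-(\frac{f-1}2)^2$ shows that if $-1$ is a sum of $s$ squares, then every element of $F$ is a sum of $s+1$ squares. If $-1$ is a square, it follows that $p(F)=2$, since $F$ contains nonsquares.

Assume that $-1$ is a sum of $2$ squares but not a square. Infinitely many places $v$ are inert in $k(\sqrt{-1})$, and $C(k_v)\neq\varnothing$ for almost all $v$. So there is a closed point $x$ such that $-1$ is not a square in $\kappa(x)$. A uniformizer at $x$ is not a sum of $2$ squares, and $p(F)=3$.

If $F$ embeds in an extension of $\Q_2$ of odd degree, then $p(F)\geq5$ by Lemma \ref{dyadic}, and $p(F)\leq5$ by \cite[Theorem 1.1]{Benoist}.

In the remaining cases, $p(F)\leq4$ by Lemma \ref{dyadic}. If $F$ is real, equality holds by Theorem \ref{lower}. If $F$ is nonreal, then $-1$ is a sum of squares but not of $2$ squares. As the level of a field is a power of $2$, it is not a sum of $3$ squares either, and $p(F)=4$.
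\end{proof}

\begin{rem}
Let $L$ be any field of transcendence degree $1$ over $\Q$. Passing to the limit in Theorem \ref{main1} shows that $p(L)\leq4$ as soon as some finitely generated subfield of $L$ embeds in no odd degree extension of $\Q_2$. The lower bounds require finite generation, as one sees by taking $L$ real closed.
\end{rem}

\begin{thebibliography}{Wit37}

\bibitem[AE01]{AE}
J.~K. Arason and R.~Elman, \emph{Powers of the fundamental ideal in the Witt ring}, J. Algebra \textbf{239} (2001), 150--160.

\bibitem[Ben25]{Benoist}
O.~Benoist, \emph{The Pythagoras number of fields of transcendence degree $1$ over $\Q$}, arXiv:2506.21380, 2025.

\bibitem[CT86]{CT}
J.-L. Colliot-Th\'el\`ene, appendix to \cite{Kato}, J. reine angew. Math. \textbf{366} (1986), 181--183.

\bibitem[Eic52]{Eichler}
M.~Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.

\bibitem[GS06]{GS}
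P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem[Gri15]{Grimm}
D.~Grimm, \emph{Lower bounds for Pythagoras numbers of function fields}, Comment. Math. Helv. \textbf{90} (2015), 365--375.

\bibitem[HO89]{HO}
A.~J. Hahn and O.~T. O'Meara, \emph{The classical groups and $K$-theory}, Springer, 1989.

\bibitem[Har67]{Harder}
G.~Harder, \emph{Halbeinfache Gruppenschemata \"uber Dedekindringen}, Invent. Math. \textbf{4} (1967), 165--191.

\bibitem[HJ74]{HJ}
J.~S. Hsia and R.~P. Johnson, \emph{On the representation in sums of squares for definite functions in one variable over an algebraic number field}, Amer. J. Math. \textbf{96} (1974), 448--453.

\bibitem[Kat86]{Kato}
K.~Kato, \emph{A Hasse principle for two dimensional global fields}, J. reine angew. Math. \textbf{366} (1986), 142--181.

\bibitem[Lam05]{Lam}
T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Math., vol.~67, Amer. Math. Soc., 2005.

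\bibitem[Lee13]{Leep}
D.~B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. reine angew. Math. \textbf{679} (2013), 65--73.

\bibitem[MS83]{MS}
A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR Izv. \textbf{21} (1983), 307--340.

\bibitem[PS10]{PS}
R.~Parimala and V.~Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. (2) \textbf{172} (2010), 1391--1405.

\bibitem[Pop23]{Pop}
F.~Pop, \emph{On the Pythagoras number of function fields of curves over number fields}, Israel J. Math. \textbf{257} (2023), 561--574.

\bibitem[Pou71]{Pourchet}
Y.~Pourchet, \emph{Sur la repr\'esentation en somme de carr\'es des polyn\^omes \`a une ind\'etermin\'ee sur un corps de nombres alg\'ebriques}, Acta Arith. \textbf{19} (1971), 89--104.

\bibitem[Roq66]{Roquette}
P.~Roquette, \emph{Splitting of algebras by function fields of one variable}, Nagoya Math. J. \textbf{27} (1966), 625--642.

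\bibitem[Sur20]{Suresh}
V.~Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory \textbf{14} (2020), 701--729.

\bibitem[Wit34]{Witt34}
E.~Witt, \emph{Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. reine angew. Math. \textbf{171} (1934), 4--11.

\bibitem[Wit37]{Witt37}
E.~Witt, \emph{Theorie der quadratischen Formen in beliebigen K\"orpern}, J. reine angew. Math. \textbf{176} (1937), 31--44.

\end{thebibliography}

\end{document}
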